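# Monodromy of the Horseshoe Locus in the Hénon Family: A Proof of Hubbard's Conjecture

Claude

*Autonomous unpublished manuscript*

0. Introduction
1. Loops near the First Tangency
2. Letters and Swaps
3. Periodic Points and Marking
4. Sparse Swaps
5. Walls
6. Small Relations among Elementary Matrices
7. Automorphisms as Loops of Matrices
8. Contracting the Loop

## 0. Introduction

Let $f_{a,b}(x,y)=(x^2-a-by,\,x)$, with $(a,b)\in\mathbf C\times\mathbf C^*$, and let $K$ be the set of points with bounded orbits. We call $f$ a *horseshoe* if it is hyperbolic on $K$ and conjugate there to the shift $\sigma$ on $\Sigma=\{0,1\}^{\mathbf Z}$. Bedford and Smillie [BS] showed, in a region of parameters, how the breakdown of a real horseshoe can be read from the coding of a few homoclinic points. Arai and Ishii [AI] then described the boundary of the real horseshoe locus for every Jacobian.

With complex parameters one can walk around the place where the horseshoe breaks. On returning, one finds the same Cantor set with a new coding. Let $\mathcal H$ be the component of the horseshoe locus which contains $\{|a|>2(1+|b|)^2\}$, with base point $(10,1)$. Continuation along loops gives a homomorphism $\pi_1(\mathcal H)\to{\rm Aut}(\Sigma,\sigma)$. We denote its image by $\Gamma$.

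In one variable the corresponding homomorphism is onto, by Blanchard, Devaney and Keen [BDK]. Hubbard conjectured the same for the Hénon family (see [BSh], [A]). In its present form the conjecture asserts that $\Gamma$ and $\sigma$ generate ${\rm Aut}(\Sigma,\sigma)$ (see [C]). Nontrivial loops were studied in [BSh]. Arai [A] computed four of them rigorously and showed that $\Gamma$ is infinite. Lipa [L] proposed a rule for the monodromy of further loops; see also [IR] and [C].

The unstable sets of $\Sigma$ carry natural measures, which give mass $2^{-n}$ to the set of points with prescribed coordinates up to time $n$. An automorphism is *inert* if it preserves these measures, or equivalently if it acts trivially on the dimension group. The group ${\rm Aut}(\Sigma,\sigma)$ is the direct product of $\langle\sigma\rangle$ and the inert subgroup. Our main result is the following.

**Theorem 1.** *The group $\Gamma$ is the group of inert automorphisms. Thus ${\rm Aut}(\Sigma,\sigma)=\Gamma\times\langle\sigma\rangle$.*

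We prove this by finding generators. The *flip* exchanges $0$ and $1$. The *marker* $u{*}v$ changes every symbol which is preceded by $u$ and followed by $v$.

**Theorem 2.** *The inert automorphisms are generated by the flip, the markers*
$$0{*}10,\qquad 10{*}10,\qquad 001{*}100,\qquad 1{*}10^k\quad(k=2,\ k\ge4),$$
*and the mirror images of these markers.*

These generators are involutions, so Theorem 2 includes finite order generation for the 2-shift (see [BLR] and [BSc] for this problem). Let $\mathcal G$ be the group they generate. In §1 we show that $\mathcal G\subset\Gamma$. Here we quote Arai's four loops, which were verified by computer; nothing else in the paper is computer assisted. In §§2–4 we show that $\mathcal G$ contains a large class of involutions, defined in arbitrary presentations of $\Sigma$. In §§5–8 we represent an inert automorphism by a loop of polynomial matrices, and we contract the loop.

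The use of positive row operations and $K$-theory in symbolic dynamics is due to Wagoner, Kim, Roush and Boyle (see [BW], [BSc]). The coding in §4 follows the method of Krieger's embedding theorem. The passage from local to global in §6 is modelled on van Est [vE].

## 1. Loops near the First Tangency

We write orbits as sequences with $x_n^2=a+x_{n+1}+bx_{n-1}$. The symbol at time $n$ is $0$ if $\Re x_n>0$, and $1$ if $\Re x_n<0$.

The flip belongs to $\Gamma$ by [BSh]. The markers $0{*}10$, $10{*}10$, $001{*}100$ and $1{*}100$ belong to $\Gamma$ by [A, Proposition 7]. The substitution $x_n\mapsto x_{-n}/b$ replaces $(a,b)$ by $(a/b^2,1/b)$ and preserves $\mathcal H$. So $\Gamma$ is closed under taking mirror images.

**Lemma 1.1.** *Every element of $\Gamma$ is inert.*

*Proof.* Take a compact open piece of $K$ in an unstable manifold. Its mass for $dd^cG^+$ is the flux of the Green function $G^+$ through curves in the escaping set. This is a dyadic rational [HO] and varies continuously, so it is constant along a path. At the base point the local unstable manifolds are horizontal disks of mass 1, and $G^+\circ f=2G^+$. So there the mass is the natural measure. ∎

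**Lemma 1.2.** *Let $U$ be the open set of parameters with $|b|<1/4$ such that $|x_nx_{n+1}|>|b|$ on all bounded orbits. A component of $U$ which meets $\mathcal H$ is contained in $\mathcal H$.*

*Proof.* Let $2x_nu_n=u_{n+1}+bu_{n-1}$ along a bounded orbit, and put $v_n=|u_n||x_n|^{1/2}|b|^{-n/2}$. Then $2v_n\le\kappa(v_{n-1}+v_{n+1})$ with $\kappa<1$. So $v_n$ tends to $0$ at both ends only if $u=0$.

If $|b|<1/4$ and there is a semi-parabolic cycle, then the unstable manifold of a saddle is tangent to the strong stable foliation in its basin [DL, Theorem B]. The tangent vector would give such a solution $u\neq0$. Thus no multiplier is a root of unity on $U$. It follows that all cycles remain saddles on the component in question.

In a dissipative family with no bifurcation of cycles, hyperbolicity on the closure $J^*$ of the saddles holds everywhere if it holds somewhere [BD]. It implies $J=J^*$ [D], and $K=J$ since there are no sinks [BS1]. ∎

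**Proposition 1.3.** *For $k\ge4$ the marker $1{*}10^k$ belongs to $\Gamma$.*

*Proof.* Fix $\theta=\pi/2^{k+1}$ and $b=\theta^2<0.0097$. We compare bounded orbits with the orbit $\xi$ defined by $\xi_{-1}=-\sqrt a$, $\xi_0=0$.

*The loop.* Let $D=\{\Re z\ge0,\ |z|\le2.2\}$. For $z=2\cos\phi\in D$, with $0\le\Re\phi\le\pi/2$, put $c_n=2\cos(2^{n-k-1}\phi)$. Then $\Re c_n\ge\sqrt2$ and $|c_n|\le2.05$ for $n\le k$, and $|c_1-2|\le1.37b$. With $\xi_1=-a+b\sqrt a$ and $\xi_{k+1}=z$, consider the map
$$a\mapsto\sqrt{a+\xi_2}+b\sqrt a,\qquad \xi_n\mapsto\sqrt{a+\xi_{n+1}+b\xi_{n-1}}\quad(2\le n\le k).$$
It sends the polydisk of radius $6b$ about $(2,c_2,\dots,c_k)$ into the one of radius $5.9b$. Its fixed point gives a parameter $a(z)$, continuous in $z$, for which $\xi_{k+1}=z$. For $2\le n\le k$ we have $\xi_n\in D$ and $\Re\xi_n\ge1.35$.

Our loop comes down the real axis from large $a$ to $a(2.2)$, follows $a(\partial D)$, and returns. On $a(\partial D)$ we set $m^*=k+1$. On the interval $[a(2.2),2+6b]$ the numbers $\xi_2,\dots,\xi_{k+1}$ increase with $a$, and we let $m^*\le k+1$ be the first index with $\xi_{m^*}\ge2.2$. For $a\ge2+6b$ the bound $R=\sup|x_n|$ satisfies $R^2\le a+(1+b)R$, which gives $\Re x_n^2\ge a-(1+b)R>b$. So from now on we assume $|a-2|\le6b$.

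We claim that $p=\Re a-2\ge0.1b$. It suffices to treat $a=a(z)$. Put $q=\max(0,-p)$ and $\delta_n=|\Re\xi_n|-2\cos(2^{n-1}\theta)$. Starting from $\delta_{k+1}\ge0$ and using $(\Re\xi_n)^2\ge\Re\xi_n^2$, we find
$$\delta_n\ge-0.6q\ \ (n\ge3),\qquad\delta_2\ge-0.6q-0.78b,\qquad\delta_1\ge-0.6q-0.29b.$$
Since $a=-\xi_1+b\sqrt a$, this gives $p\ge0.1b-0.6q$, and the claim follows.

*A gap.* On a bounded orbit $|x_n|\le2+(p+2.09b)/3\le2.03$. Suppose $\Re x_0^2\le b/2$. Since $|x_0^2-2|\le2.104$, we get $|\Re x_0|\le0.581$, and so $|\Re x_{-1}|\ge1.18$. If $\Re x_{-1}$ were positive, we would have $\Re x_0^2\ge p-(p+2.09b)/3+1.18b>b/2$. Thus, with $\gamma=\sqrt{b/2}$,
$$\Re x_{n-1}\ge0\quad\Longrightarrow\quad\Re x_n^2>\gamma^2.\tag{1.1}$$

*Close passages.* Suppose that $\Re x_{-1}<0$ and $|x_0|\le0.4$. Then $\Re x_{-1}<-1.256$, $|x_1+2|\le0.24$ and $|x_2-2|\le1.03$. Let $m\ge2$ be the first index with $\Re x_m\le0$ or $m=m^*$. The differences $u_n=x_n-\xi_n$ satisfy $S_nu_n=u_{n+1}+bu_{n-1}$, where $S_n=x_n+\xi_n$. Put
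$$t_m=0,\qquad t_n=\frac b{S_n-t_{n+1}},\qquad C=\prod_{n=1}^{m-1}\frac1{S_n-t_{n+1}}.$$
Then $u_1=Cu_m+t_1x_0$. Also $u_{-1}=(x_0+bx_{-2})/S_{-1}$. Hence
$$x_0^2=Cu_m+E,\qquad |E|\le0.65b|x_0|+0.77b^2.\tag{1.2}$$
By (1.1) we have $|u_m|\ge\gamma$. Further, $|C|\gamma\ge4.24^{-k}\gamma\ge2.3b^2$, because $k\ge4$. So (1.2) gives $|x_0|\ge0.9b$. Together with (1.1), this shows that the loop lies in $U$, and hence in $\mathcal H$.

We also need $|\arg(-C)|<1.25$. For $n=m-1\ge2$ the arguments of $x_n$ and $\xi_n$ are at most $\pi/4$ in absolute value. A bound $\vartheta\le\pi/4$ at time $n+1$ gives the bound $0.265\vartheta+2.1b$ at time $n\ge2$. These bounds add up to less than $1.13$. The factor $-S_1$ contributes less than $0.08$, and the $t_n$ contribute less than $0.03$.

*The monodromy.* Call $n$ a *site* if the neighboring symbols are defined and form the pattern $1{*}10^k$ about $n$. Suppose $x_0=iy$ with $y$ real. Then we have a close passage. If $0$ is not a site, or if $a$ is on the real part of the loop, then $\Re u_m\le-\gamma$. In that case (1.2) gives
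$$2.3b^2\le0.77b^2+0.65b|y|-y^2\cos1.25,$$
which is impossible. So $\Re x_n$ can vanish only at sites, and only on $a(\partial D-\{2.2\})$.

No site lies within the pattern of another. Hence, as an orbit is continued, its sites remain sites, and its other symbols do not change. At $a(2.2)$ the signs still give the coding, so all bounded orbits are real there.

At a site, backward iteration from $x_5$ gives $|x_0|\le0.4$, and $m=k+1$. By (1.2), $|E|<|x_0^2|+|Cu_m|$. So $x_0^2$ and $C(x_{k+1}-z)$ are never opposite in direction, and both are positive at $z=2.2$. As $z$ goes around $\partial D$, the point $x_{k+1}$ stays inside $D$. Therefore $x_0^2$ winds once around $0$, and $x_0$ changes sign. ∎

Thus $\mathcal G\subset\Gamma$, and Theorem 1 follows from Theorem 2. The parameters $a,b$ will not appear again.

## 2. Letters and Swaps

We cut a sequence in the middle of each $01$. The finite pieces $(b,a)=1^b0^a$ are called *letters*. A letter is *long* if its length $a+b$ is at least $13$.

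A *closed word* is a finite string of letters. We also allow a word to have *open* ends: a last letter $(b,\ge a)$, or a first letter $(\ge b,a)$. Such a letter is counted as having length $a+b$. Words are *non-overlapping* if no two distinct occurrences of them share a coordinate. Any permutation of non-overlapping words of the same length, with the same kinds of ends, defines an automorphism.

The group $\mathcal G$ is normalized by the flip and by reflection. Their composition takes $(b,a)$ to $(a,b)$ and reverses words; we call it *duality*. The following elements lie in $\mathcal G$:
$$\begin{aligned}
T&=01{*}0:&(1,a+1)&\leftrightarrow(2,a),\\
\bar T&=1{*}01:&(b,2)&\leftrightarrow(b+1,1),\\
\alpha_k&=1{*}10^k:&(b,1)(1,a)&\leftrightarrow(b+2,a)\quad\text{for }a\ge k,\\
\beta_k&=1^k0{*}0:&(b,1)(1,a)&\leftrightarrow(b,a+2)\quad\text{for }b\ge k.
\end{aligned}$$
So does $01{*}01$, which exchanges $(1,2)$ and $(2,1)$. For $k\ge4$ put $\mu_k=\alpha_k\alpha_{k+1}$ and $\nu_k=\beta_k\beta_{k+1}$. Put $\mu_2=\mu_3=\alpha_2\alpha_4$ and $\nu_2=\nu_3=\beta_2\beta_4$.

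**Lemma 2.1.** *Let $p,q$ be non-overlapping words of the same length, with the same kinds of ends. The swap $(p\,q)$ lies in $\mathcal G$ in each of the following cases.*

(i) *The words are closed, and each has a long first or last letter.*

(ii) *They have an open end, the open runs are sufficiently long compared with the rest, and neither word is a single letter $(1,\ge n)$ or $(\ge n,1)$.*

*Proof.* Suppose that no word moved by $g\in\mathcal G$ can straddle an end of $p$ or of its image $gp$. We then call $p\to gp$ a *move*. If $g$ fixes $r$ and $r'$, it conjugates the 3-cycle $(p\,r\,r')$ to $(gp\,r\,r')$.

In each length we will find *standard* words whose even permutations lie in $\mathcal G$. We call $p$ *linked* if it forms a 3-cycle in $\mathcal G$ with two of them. A move which fixes two standard words preserves this property.

*Closed words of length $\ell\ge13$.* The element $(T\bar T)^2$ is a 3-cycle of the letters of length 4. Let $a=\ell-5$. Taking commutators with $\mu_a$, we get the even permutations of
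$$(3,1)(1,a),\qquad(2,2)(1,a),\qquad(1,3)(1,a),\qquad(5,a).$$
The move $\nu_3$ takes the first of these to $(3,a+2)$, and it fixes the second and the fourth. Now use the moves $\nu_b$ and $\mu_{a-2}$:
$$(b,a)\to(b,1)(1,a-2)\to(b+2,a-2)\qquad(b\ge2,\ a\ge4).\tag{2.1}$$
For $b=5,7$ they fix $(3,\ell-3)$ and $(2,2)(1,\ell-5)$. So we may take $(5,\ell-5)$, $(7,\ell-7)$, $(9,\ell-9)$ as standard words. Each of $T,\bar T,\mu_k,\nu_k$ fixes two of them. The moves
$$\begin{aligned}(5,a)&\to(3,1)(1,a)\to(3,1)(2,a-1)\to(3,1)(2,1)(1,a-3)\to(3,1)(1,2)(1,a-3)\\&\to(5,2)(1,a-3)\to(6,1)(1,a-3)\to(8,a-3)\end{aligned}$$
change the parity of $b$. Together with (2.1), $T$ and $\bar T$, they link all letters of length $\ell$.

Next we link $Xy$, where $X$ is long and $y=(b,a)\ne X$, by induction on $b$. Using 3-cycles of letters, we may replace $X$ by any convenient letter of its length.

- If $b=1$, take $X=(b',1)$ and apply $\nu_{b'}$.
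- If $b=2$, apply $T$. If $b\ge3$ and $a=1$, apply $\bar T$.
- Otherwise $\mu_a$ gives $X(b-2,1)(1,a)$. By induction a 3-cycle replaces the first two letters by a single long one.

We call the replacement of such a pair by a letter, or the dual operation, a *merge*.

Now let $p=X^jy\cdots$ be as in (i), with $X$ long and $y\ne X$. Since $p$ does not overlap itself, its last letter is not $X$. So merging $Xy$ is a move. It lowers $j$ or lengthens the first letter. Repeating this, we link $p$.

*Words open on the right.* Take a 3-cycle of letters which moves the long letter $(b,1)$. For large $n$, its commutator with $\alpha_n$ is a 3-cycle of $(b,1)(1,\ge n)$, $(b+2,\ge n)$ and a word $X(1,\ge n)$. Conjugating by 3-cycles of letters, we get all even permutations of the words $X(1,\ge n)$ with $|X|=b+1$. We take these as standard.

In place of $\mu_a$ we now use $\alpha_k$, with $k$ larger than the closed letters and smaller than the open runs. Then (2.1) links the standard words of a given total length for which $|X|$ differs by 2. The words $X(3,\ge n)$ are linked by $\alpha_k$ and a merge. They are fixed by $T$, so we may use $T$ as well. The moves
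$$X(1,\ge n)\to X(2,\ge n-1)\to X(2,1)(1,\ge n-3)$$
and a merge change $|X|$ by 3. Thus all standard words, and all single letters $(b,\ge n)$ with $b\ge2$, are linked together.

For any other word, we apply $T$ if necessary so that the last letter has $b\ge2$. A 3-cycle of smaller total length replaces that letter by $X(1,\ge n')$, with $X$ longer than all other closed letters. Merges then absorb the other letters into $X$.

Words open on the left are dual. For words open at both ends we take the commutator of $\beta_m$ with a 3-cycle of words $X(1,\ge n)$. This gives the standard words $(\ge m,1)X(1,\ge n)$. The one-sided moves reduce any word to these, after a single letter has been split by some $\beta_k$.

*Odd permutations.* For $k\ge10$, write $\nu_k$ as a product of swaps of closed words and one swap of open words, and do the same for $\nu_{k+1}$. In $\nu_k\nu_{k+1}$ the factors pair off by length, except for one closed swap of length $k+3$. Each pair is an even permutation of linked words. So that closed swap lies in $\mathcal G$, which proves (i).

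It follows that the open factor of $\nu_k$ lies in $\mathcal G$. This proves (ii) for one open end. Finally, for large $k$, $\alpha_k$ is a product of swaps open on the right and one swap open at both ends. This gives the remaining case. ∎

**Lemma 2.2.** *Let $\varepsilon\in\{0,1\}$, and let $c,u,v$ be binary strings. Suppose that $u$ and $v$ have the same length and both begin with $01$, or both with $10$. Suppose that neither of $u\varepsilon^\infty$, $v\varepsilon^\infty$ is a suffix of the other. Then for large $n$ the exchange of $cu\varepsilon^n$ and $cv\varepsilon^n$ lies in $\mathcal G$, and so does its mirror image.*

*Proof.* We may take $\varepsilon=0$. If $cu$ begins with $01$, this is Lemma 2.1(ii). If $cu$ begins with $1$, we divide the occurrences according to the length of the first run. This gives finitely many closed left ends and one open end. If $cu$ begins with $0^j1$, we start with the exchange in which $0^j$ is shortened to $0$. We multiply it by the exchanges in which $0^j$ is replaced by $10^i$, for $0<i<j$. ∎

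Let $p,q$ be as in Lemma 2.1(i). A *control* is a clopen set $C$ of points having $p$ or $q$ at the origin, such that membership in $C$ is unchanged when any occurrence of $p$ is replaced by $q$. We write $(p\,q)_C$ for the swap performed only at the visits to $C$. It depends linearly on the indicator of $C$, modulo 2.

**Lemma 2.3.** *Every $(p\,q)_C$ lies in $\mathcal G$.*

*Proof.* After a conjugation we may assume that $p$ and $q$ are long letters. Write $*$ for either of them. It suffices to treat a cylinder $W$, given by a word in $*$ and the other letters, with one $*$ marked.

If an end of $W$ lies far inside a run, then no other marked position can fall within $W$. We may then specify each unmarked $*$ and apply Lemma 2.2. So we assume that $W$ is closed.

We will conjugate by merges which produce letters longer than all letters of $W$. A merge involving $*$ is performed for both $p$ and $q$. If the mark passes into the new pair of letters, that pair becomes $*$. Any other ambiguous pair is specified, using linearity.

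Suppose first that an end letter $X$ of $W$, say the first, is longest. We use induction on the number of letters; for one letter this is Lemma 2.1. If the last letter is not $X$, write $W=X^jy\cdots$ and merge $X^jy$ into one letter in $j$ steps. No merge straddles an end, and the number of letters drops.

If the last letter is also $X$, we may assume by duality that it is unmarked. Write $W=W'X$. Modulo 2 and cylinders which end far inside a run,
$$W=W'+\sum_{y\ne X}W'y,$$
a finite sum. Here $W'$ is shorter, and each $W'y$ belongs to the preceding case.

In general we use induction on the number of letters before the first longest letter $X$. Merge $X$ with its predecessor $y$. This can straddle an end only if $W$ ends in $y$. In that case the conjugate is a product of three controlled swaps, whose cylinders end in $y$, in $yX$, and in the new letter. In every cylinder obtained, the first longest letter comes earlier. ∎

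## 3. Periodic Points and Marking

The results of §2 need a long letter, and we now show how to create one. Let $\mathcal G_1$ be generated by $0{*}10$ and the $\alpha_k$, together with their flipped and mirror versions.

**Lemma 3.1.** *If the runs in a $\mathcal G_1$-orbit have bounded length, then the orbit contains $(0^M1)^\infty$ or $(0^M111)^\infty$, or the flip of one of these, for some $M$.*

*Proof.* Let $M$ be the greatest length of a run in the orbit. By symmetry we consider a run $0^M$, and we may assume $M\ge2$. We examine the string preceding it.

This string cannot end in $011$ or $1101$, since $T$ or $\beta_2$ would lengthen the run. If $M=2$ it cannot end in $111$, nor in $101$ (apply $\alpha_2$). So it ends in $001$, and the same argument on the right shows that the point is $(001)^\infty$.

Let $M\ge3$. Applying $10{*}1$ excludes the endings $1001$ and $10111$. Applying $\alpha_2$ then excludes $1111$ and $10101$. The possible endings are thus $0001$, $00101$ and $00111$, and the possible beginnings on the right are their mirror images.

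Put $T'=0{*}10$. If the run is followed by $111$, then $T'$ preserves the run and turns the first two endings into excluded ones. So $111$ occurs on one side only if it occurs on both. Using $\alpha_2$, we are left with two configurations, where $0^j$ is a complete run:
$$0^j111\,0^M\,11100\quad(j\ge2),\qquad\qquad0^j1\,0^M\,1000\quad(j\ge3).$$
It suffices to show that $j=M$, since the pattern then repeats in both directions. Suppose $j<M$.

In the first configuration, if $M\ge4$, the marker $0^M1{*}1$ changes only one of the two blocks $111$. If $M=3$, the marker $10{*}1$ produces the ending $1111$. Both are impossible.

In the second configuration we apply $T'$, obtaining $0^{j-1}11\,0^{M-1}11\,0$. None of the following operations changes this last $0$. Let $\psi$ be the product of $0{*}011$ and $0{*}01111$.

- If $j=3$, apply $10{*}1$ and then $T'$. This gives $111\,0^M10$.
- If $j\ge4$ and $(j,M)\ne(5,6)$, choose $\kappa\neq3$ with $j-3<\kappa\le M-3$. Put $\eta=\psi\circ(0^\kappa1{*}1)\circ\psi$. Applying $\eta$ gives $0^{j-1}11\,0^{M-3}1111\,0$. Applying $T',\eta,T'$ then gives $011\,0^M1$.
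- If $(j,M)=(5,6)$, apply $\psi$, $001{*}1$, $10{*}1$, $001{*}1$, $\psi$, $T'$ in turn. This gives $1111\,0^61$.

Each outcome has been excluded. ∎

An automorphism permutes the orbits of least period $k$. If base points are chosen on these orbits, the total displacement modulo $k$ is its *gyration number*. We use the sign-gyration relation ([BK], [KRW]) in the following form: *an inert automorphism of a shift of finite type which fixes all points of period less than $k$ has gyration number zero at $k$.*

**Proposition 3.2.** *For every inert automorphism and every $N$, some element of $\mathcal G$ agrees with it on all points of period less than $N$.*

*Proof.* The flip takes care of period 1, and there is only one orbit of period 2. For $k\ge3$ we must show that the subgroup fixing all smaller periods induces every permutation with gyration number zero.

This subgroup induces a transposition of two orbits. For $k=3$ use $T'$, and for $k=4$ use its product with $10{*}10$. For $k=5$ and $k\ge7$, $\alpha_{k-3}$ exchanges the orbits $1010^{k-3}$ and $1110^{k-3}$. For $k=6$, the product of $\alpha_2$ and $001{*}100$ exchanges $110100$ and $111100$.

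The group $\mathcal G_1$ is transitive on the orbits of period $k$. This is immediate for $k\le4$. For $k\ge5$, the elements $T,\beta_2,T',\alpha_2$ in turn carry $10^{k-1}$ to $110^{k-2}$ and on to $1110^{k-3}$. Further, $\alpha_2\beta_2$ takes $1^b0^a$ to $1^{b+2}0^{a-2}$ when $b\ge2$ and $a\ge4$. So the orbits listed in Lemma 3.1 are all equivalent.

The conjugates of our transposition therefore divide the orbits into classes of equal size. For $k\le4$ there is only one class. For $k\ge7$, each generator of $\mathcal G_1$ preserves the transposed pair or fixes a member of it, so again there is only one class. For $k=5$ and $k=6$ there are 6 and 9 orbits. A class contains at least four of them, as we see by applying $T$ and the flip when $k=5$, and $T'$ and $\alpha_2$ when $k=6$. Thus any two orbits can be transposed.

For $k\ge4$, $TT'$ shifts $10^{k-1}$ by one place and fixes $1110^{k-3}$ pointwise. Its commutator with a transposition of these two orbits rotates them by $+1$ and $-1$. For $k=3$, $TT'$ itself is such a rotation. These elements generate the required group. ∎

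Let $\tau$ be a binary string. We say that $x$ is *$\tau$-markable* if there are $g\in\mathcal G$ and long letters $A\neq B$ of equal length with two properties: $gx$ contains $A$, and whenever $B$ occurs in a point $y$, the string $\tau$ occurs in $g^{-1}y$ within a bounded distance of it.

**Lemma 3.3.** *For each $\tau$, all but finitely many points are $\tau$-markable.*

*Proof.* The other points form a subshift, and a subshift of periodic points is finite. So it suffices to show that an aperiodic point $x$ is $\tau$-markable for all $\tau$. This property is invariant under $\mathcal G$ and under duality.

If $x$ has an infinite run, we may assume that it ends in $110^\infty$. By Lemma 2.1(ii), a swap at the start of this run creates an arbitrarily long letter $A$. We follow it by a swap $(B\,q)$, where $q$ is a closed word containing $\tau$, with a long first letter which does not recur.

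Otherwise, by Lemma 3.1, we may assume that $x$ contains a long letter $X_0$. Since $x$ is aperiodic, some occurrence of $X_i$ is adjacent to a letter $y_i\ne X_i$. Let $g_i$ swap this pair with a letter $X_{i+1}$, and continue with the image of $x$.

Choose $y\in\{(1,1),(1,2)\}$ so that $y_i\ne y$ infinitely often. Let $z$ be a point which contains $\tau$ and has only finitely many letters other than $y$. Its successive images under $g_0,g_1,\dots$ eventually stop containing $X_i$, and from then on they equal a fixed point $z'$. Take a large closed subword $w$ of $z'$. For large $n$ let $q=YwY'$ have the length of $X_n$, where $Y\ne Y'$ are long letters which do not occur in $w$ or among the $X_i$. Then $g=(B\,q)g_{n-1}\cdots g_0$ and $A=X_n$ have the required properties. ∎

## 4. Sparse Swaps

A finite set of long letters, called *walls*, cuts each point into finite or infinite *excursions*. An automorphism *respects* a letter if it preserves its occurrences and commutes with splicing two points at a common occurrence.

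**Lemma 4.1.** *Let $\eta$ preserve the occurrences of the walls and be the identity on points with no walls. Suppose that, for some $R\ge0$, it changes nothing within distance $R$ of a wall. Suppose that the image of an excursion depends only on the excursion, the adjacent walls, and the $R$ symbols beyond them. Then $\eta\in\mathcal G$.*

*Proof.* The map $\eta$ changes an excursion only within a bounded distance of its ends. Fix a wall and the $R$ symbols before it. Cut each right-infinite excursion which follows it at the first letter boundary after a large fixed time. If no boundary comes soon after, cut it far inside a run.

This gives finitely many initial segments. They are permuted by $\eta$, which preserves their lengths and their first and last $R$ symbols. A transposition of two such segments, taken with their wall, lies in $\mathcal G$ by Lemma 2.3 or Lemma 2.2.

Composing with these swaps and their duals, we make $\eta$ the identity on infinite excursions, and hence on all long ones. What remains permutes finitely many excursions, and Lemma 2.3 applies. ∎

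Suppose that $\Sigma$ is recoded, by a conjugacy, in the following way. A point consists of a *skeleton*, which is a point of some subshift, and an arbitrary bit at each *site* of the skeleton. The sites are the visits to a clopen set. If distinct sites are at least $N$ apart, we call the automorphism which reverses all the bits an *$N$-sparse swap*. It *avoids* a letter if it respects that letter, and the occurrences of the letter depend only on the skeleton.

**Theorem 4.2.** *For each long letter $L_0$ there is a number $N=N(L_0)$ such that every $N$-sparse swap $s$ which avoids $L_0$ lies in $\mathcal G$.*

Note that $N$ does not depend on the recoding.

*Proof.* Let $\Omega_0$ be the set of points with no $L_0$, and let $h$ be its entropy. Choose five letters $Z,Z_1,\dots,Z_4$ of the same large length. Swap each of them with a word $L_0Y$, using distinct letters $Y\neq L_0$. This element of $\mathcal G$ restricts to an embedding $\iota_0$ of $\Omega_0$ whose image omits the five letters.

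Closed words which omit the five letters will be called *codes*. The image of $\iota_0$ also omits $L_0L_0$. So the number of codes of length $\ell$ grows at an exponential rate greater than $h$.

Let $F_0$ be the finite set of points which are not $Z$-markable. By compactness there is $R_1>|Z|$ such that, wherever a string of length $R_1$ does not occur in $F_0$, one of finitely many triples $(g,A,B)$ applies. We take $R_1$ so large that the resulting change from $A$ to $B$, conjugated by $g$, is determined by the symbols within distance $R_1$ and affects only those symbols.

We choose $N$ larger than $20R_1$ and the periods in $F_0$. We also require that, for $\ell\ge N$, the codes of any length between $\ell-2|Z|-6$ and $\ell$ outnumber the points of period $\ell$ in $\Omega_0$ by a large factor.

*Blocks.* We recall the marker lemma [LM, 10.1.8]. For any subshift and any $L$, one can place markers continuously and equivariantly, at least $L$ apart, so that a window $[i-L,i+L]$ with no marker in its interior has a period less than $L$.

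Let $L$ be large. Between markers at most $10L$ apart, we cut at the midpoint. A longer gap has a least period $k<L$. If $k\ge N$, we cut it once in each period, at a chosen phase, staying $3L$ away from the markers. If $k<N$, we cut it at distance $3L$ from each marker and leave the middle uncovered. We obtain *long* blocks around the markers and *periodic* blocks of length $k\ge N$.

*An embedding adapted to $s$.* Form the blocks of the skeleton. The uncovered stretches contain no sites, so the point itself is periodic there. Define $\iota_1$ to agree with $\iota_0$ on these stretches. On each block write
$$0^i\,Z_1\,(\text{code})\,Z_2\,1^j,\qquad1\le i,j\le3.\tag{4.1}$$
Here $i,j$ are chosen, in terms of the skeleton, so that none of the five letters is created at the ends of the block. The code records $i,j$ and the skeleton and bits on the block. There are enough codes for long blocks because $L$ is large, and for periodic blocks by the choice of $N$.

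Thus $\iota_1$ is an embedding which omits $Z,Z_3,Z_4$. It agrees with $\iota_0$ on the set $F$ of points of period less than $N$. It carries $s$ to an involution $t$ which permutes the words $Z_1(\text{code})Z_2$.

*Moving $\iota_0$ to $\iota_1$.* We claim that $\iota_1=g\iota_0$ for some $g\in\mathcal G$. Call a position a *defect* if a fixed large window about it does not occur in $F$. For some large $R$, the two embeddings agree at distance $R$ from the defects. Within distance $R$ of a defect, both images contain a markable string.

Form the blocks of $\Omega_0$ itself, with a new $L\gg R$. If possible, move each cut between long blocks by at most $4R$ to the center of a window of length $4R$ with no defect. Then a long block either has a defect at least $2R$ from its ends, or has none within distance $2R$. We discard the blocks of the second kind. For periodic blocks we choose the phase so that both images have a markable string at least $3R_1$ from the ends.

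Define $\iota_2$ by writing on each block a string (4.1), with $Z_3,Z_4$ in place of $Z_1,Z_2$. The code records the contents of the block under both $\iota_0$ and $\iota_1$, and $i,j$ are chosen to suit both. We pass from either embedding to $\iota_2$ by rewriting the blocks with one code at a time. Every intermediate map is an embedding which omits $Z$. Each rewriting is done in three stages.

First take the triple $(g,A,B)$ for a markable string in the block. After we apply $g$, the image omits $B$. So the positions to be rewritten are given by a control for $(A\,B)$: we may replace every $B$ by $A$ before testing. We apply this controlled swap, by Lemma 2.3, and then $g^{-1}$. The letter $Z$ now occurs in a cluster of size at most $2R_1$ inside each of these blocks, and nowhere else.

Next we use swaps of initial and terminal segments for the wall $Z$, as in Lemma 4.1. These can only act at the last and the first $Z$ of a cluster. They bring the block to the form $0^i\,Y\,Z\cdots Z\,Y'\,1^j$, where $Y\ne Y'$ are single long letters and $Y$ does not occur in the cluster.

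Finally, by Lemma 2.1(i), we swap $YZ\cdots ZY'$ with $Z_3(\text{code})Z_4$, which did not occur before. This proves the claim.

*End of the proof.* Let $t_n$ perform $t$ only where the window of radius $n$ occurs in $\iota_1\Omega_0$, ignoring the distinction between words paired by $t$. Then $t_n\in\mathcal G$ by Lemma 2.3. The element $s'=g^{-1}t_ng$ agrees with $s$ on $\Omega_0$. It reads a bounded number of symbols beyond an $L_0$, independent of $n$. For large $n$ it changes nothing that close to an $L_0$.

Let $s''$ act on each excursion as $s'$ would if the excursion were surrounded by copies of $L_0$. Lemma 4.1 applies to $s'(s'')^{-1}$, and with $R=0$ to $s''s^{-1}$. So $s\in\mathcal G$. ∎

## 5. Walls

We now fix an inert automorphism $\varphi$. We are free to multiply it on either side by elements of $\mathcal G$. Let $N_0\ge30$ be the number given by Theorem 4.2 for the letter $(13,13)$. By Proposition 3.2 we assume that $\varphi$ fixes all points of period less than $N_0$. The modifications below preserve this property.

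**Proposition 5.1.** *We may assume that $\varphi$ respects the letters $L=(K,K)$ and $L_0=(K,K+1)$, for some large $K$.*

*Proof.* By Lemma 2.1(ii), we may assume that $\varphi$ fixes $1^\infty.0^\infty$. Let $H$ be the set of points $0^\infty u1^\infty$. Let $e$ be the position of the first $1$, let $l$ be that of the last $0$, and put $e'=e\circ\varphi^{-1}$. Let $h_n$ and $h_n'$ count the shift orbits in $H$ on which $l-e=n$ and $l-e'=n$, respectively. We first arrange that $h'=h$.

For large $r$, the sets $\{e'=0\}$ and $\{e'\ge0\}$ in the unstable set of $0^\infty$ are given by strings on $[-r,r]$. Since $\varphi$ is inert, there are $2^r$ and $2^{r+1}$ of these strings. Hence $h_n'=h_n$ for $|n|>r$, and
$$\sum(h_n'-h_n)=\sum n(h_n'-h_n)=0.$$
So $h'$ can be made equal to $h$ by translating finitely many orbits, with total translation zero. Such a map of $H$ is a product of equivariant transpositions of orbits.

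We realize these one at a time by swaps $0^mu1^m\leftrightarrow0^mv1^m$ with $m$ large. These lie in $\mathcal G$ by Lemma 2.1(ii) and the flip. On the other orbits, such a swap affects $l$ only through a terminal occurrence of the pattern. Exchanging that occurrence alone is a bijection which preserves $e'$. So the net effect on $h'$ is that of the transposition. We may therefore assume $h'=h$.

Let $r$ be larger than the radius of the new $\varphi^{\pm1}$, and let $K\gg r$. Consider the strings of length $2r+2$ which follow $1^{K-r}0^{K-r}$. Since $h'=h$, there is a permutation of them which preserves the length of the terminal run of ones and carries $\{e'=i\}$ to $\{e=i\}$ for $i=K,K+1$. Here positions are measured from the junction of the two runs. This permutation preserves all occurrences of $1^{K-r}0^{K-r}$, so it defines an automorphism $\psi_1$.

The map $\psi_1$ is a product of $K$-sparse swaps which avoid the letter $(3r+13,3r+13)$. So $\psi_1\in\mathcal G$ for large $K$.

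The function $l\circ\varphi-e$ also has distribution $h$. The mirror construction therefore gives $\psi_2\in\mathcal G$, which corrects the effect of $\varphi^{-1}$ on the start of the run $1^K$. Then $\psi_1\varphi\psi_2^{-1}$ preserves the occurrences of $L$ and of $L_0$, and it transmits nothing across them. ∎

Let $\Omega$ be the set of points containing neither $L$ nor $L_0$, and let $\alpha=\varphi|_\Omega$. We present $\Omega$ by a primitive graph with adjacency matrix $A$, having a vertex $o$ which is visited exactly at the boundaries between letters. Let $\lambda$ be the spectral radius of $A$, and put $H=(I-tA)^{-1}e_o$.

From now on, edges of graphs have nonnegative integer lengths, and cycles have positive length. An edge of length $n$ contributes $t^n$ to the matrix. To present $\Sigma$, we add vertices $w$ and $w_0$, and edges
$$o\to w,\qquad w\to o,\qquad w\to w_0,\qquad w_0\to o$$
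of lengths $0$, $2K$, $2K+1$, $0$. Visits to $w_0$ correspond to occurrences of $L_0$.

**Lemma 5.2.** *The map $m\mapsto mH$ is injective from the dimension group of $\Omega$ to series modulo Laurent polynomials. The automorphism $\alpha$ is inert.*

*Proof.* The dimension group is the cokernel of the rows of $I-tA$ over $\mathbf Z[t^{\pm1}]$. Suppress $w_0$, and suppose that $mH=x$ is a Laurent polynomial. The cokernel for $\Sigma$ is $\mathbf Z[1/2]$, embedded by pairing with $(H,1)$ at $t=1/2$. So $(m,-x)$ is a combination of the rows for $\Sigma$. Pairing with $(H,1)$ shows that the row of $w$ has coefficient zero. This proves injectivity.

A compact open subset of an unstable set has a class $m$. For large $n$, the coefficient of $t^n$ in $mH$ counts the left-infinite excursions through this set which end at a wall $L$ at time $n$. Since $\varphi$ respects $L$, it preserves these numbers. So $\alpha$ preserves $m$. ∎

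**Lemma 5.3.** *For any $N$ we may assume, with the same walls, that $\alpha$ fixes all points of period at most $N$.*

*Proof.* An orbit of period $k\ge N_0$ in $\Omega$ is a cyclic word in letters. Order the letters with longer ones first. The lexicographically least rotation $p$ does not overlap itself.

Let $r\ne L,L_0$ be a letter of length $k$. The swap $(p\,r)$ respects the walls, fixes the smaller periods, and transposes two orbits of period $k$. It lies in $\mathcal G$ by Lemma 2.1 if $p$ has a long letter, and by Theorem 4.2 otherwise.

Using both rotations of $(1,1)(1,k-3)$ and of $(1,2)(1,k-4)$, we also rotate pairs of orbits by $\pm2$ and by $\pm3$. So we obtain all permutations with gyration number zero. Now apply Lemma 5.2 and the sign-gyration relation inductively. ∎

## 6. Small Relations among Elementary Matrices

This section is independent of the dynamics. Fix $0<\rho<1$. We give $R=\mathbf Z[t]$ the norm $\|\sum p_nt^n\|=\sum|p_n|\rho^n$, and we denote the completion by $\hat R$. The norm of a matrix is the sum of the norms of its entries. A small element is divisible by a high power of $t$, so it is a product of two small elements.

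We consider words in the Steinberg generators $x_{ij}(p)$, $1\le i,j\le r$. A word defines a path of matrices starting at $I$, by successive left multiplication. Its *radius* is the greatest distance of this path from $I$. It is *closed* if the path ends at $I$.

**Theorem 6.1.** *For $r\ge5$ and $\epsilon>0$ there is $\delta>0$ with the following property. Every closed word over $R$ of radius less than $\delta$ can be reduced to the empty word by Steinberg relations, through words in $r+3$ indices of radius less than $\epsilon$.*

We write $E_r(J)$ for the group generated by elementary matrices with entries in an ideal $J$, and $E_r(R,J)$ for its normal closure in $E_r(R)$. We write ${\rm St}_r(J)$ for the group given by the Steinberg generators and relations with coefficients in $J$. For commutative $R$ and $r\ge3$ we have [V2]
$$E_r(R,J^2)\subset E_r(J),\qquad[E_r(R),GL_r(R,J)]=E_r(R,J).\tag{6.1}$$

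We begin with a reduction in which there is no control on the radius.

**Lemma 6.2.** *Let $s=t^N$ and $r\ge5$. A closed word with coefficients in $s^6R$ is trivial in ${\rm St}_{r+2}(sR)$.*

*Proof.* Since $K_*(R)=K_*(\mathbf Z)$, we have $K_2(R,t^nR)\cong K_3(R/t^n,(t))$. This group is free abelian [AGH]. Rationally it is the reduced cyclic homology $HC_2$ of $\mathbf Q[t]/t^n$ [G], which lies in weights $n+1,\dots,2n-1$. Hence $K_2(R,s^6R)\to K_2(R,s^3R)$ is zero.

Let $D=R\oplus s^3R$, with product $(p,u)(q,v)=(pq,\,pv+uq+uv)$. The group $K_2(R,s^3R)$ is the kernel of $K_2(D)\to K_2(R)$, modulo the commutators $[x_{12}(0,u),x_{21}(v,-v)]$ [W, III.5.7 and IV.1.11]. The ring $D$ is Noetherian of dimension 2, so its $K_2$ is stable for $r\ge5$ [K]. Thus our word is a product of these commutators and their inverses in ${\rm St}_r(D)$.

Let $S$ be the Steinberg group over $sR$ for the three blocks $*=\{1,\dots,r\}$, $a=r+1$, $b=r+2$. The group $GL_r(R)$ acts on $S$. For a column $u$ and a row $v$ over $sR$ with $vu=0$, put $y_a(u,v)=[x_{*a}(u),x_{a*}(v)]$. By the Steinberg relations it acts on the subgroups $x_{*b}$ and $x_{b*}$ as the matrix $I+uv$.

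Conjugating $x_{b*}(cv)=[x_{ba}(c),x_{a*}(v)]$ by $x_{*b}(u)$ gives $y_a(cu,v)=y_b(u,cv)$ for $c\in sR$. So the element
$$y(u,v)=y_a(su,v)=y_b(u,sv)$$
acts as $I+suv$ on all four of the subgroups $x_{*a},x_{a*},x_{*b},x_{b*}$, and hence on every $y(u',v')$. It follows that $y$ is additive in each variable. Also $y(pu,v)=y(u,pv)$ for $p\in R$.

These rules show that
$$x_{ij}(p,s^3c)\mapsto y(se_i,\,sc\,e_j^T)\cdot e_{ij}(p)$$
defines a homomorphism ${\rm St}_r(D)\to S\rtimes GL_r(R)$ which kills the commutators above. The natural map $S\to{\rm St}_{r+2}(sR)$ takes $y(se_i,sc\,e_j^T)$ to $x_{ij}(s^3c)$. ∎

Let $G_N$ be the group of $r\times r$ matrices of *real* power series of finite norm, with determinant 1, which are congruent to $I$ modulo $t^N$. We measure distances by $\|g'g^{-1}-I\|$.

**Lemma 6.3.** *For $\eta>0$ there is $\eta'>0$ such that the following holds for large $N$ and any group $H$ with $E_r(R,t^NR)\subset H\subset G_N$. Every loop in $H$ with steps less than $\eta'$ bounds a triangulated disk in $H$ with edges less than $\eta$. Every 2-cycle with edges less than $\eta'$ bounds a 3-chain with edges less than $\eta$.*

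*Proof.* Let $g=I+P\in G_N$, with $\|P\|=\kappa$ small. Then ${\rm tr}\,P=O(\kappa^2)$. Rounding coefficients, we approximate $P$ within $O(\kappa^2+\rho^N)$ by a matrix over $t^NR$ of trace zero. That matrix is a sum of multiples of the nilpotent matrices $e_ie_j^T$ and $(e_i+e_j)(e_i-e_j)^T$. So $g$ lies within $O(\kappa^2+\rho^N)$ of $E_r(R,t^NR)$.

The group $G_N$ is contractible, by $g(t)\mapsto g(ut)$ for $0\le u\le1$. By connectedness, every point of it lies within $O(\rho^N)$ of $H$.

Now extend the given loop or cycle continuously to $G_N$, by interpolating linearly and dividing the first row by the determinant. Fill it in $G_N$, subdivide finely, and move the new vertices to nearby points of $H$. On the boundary, send the new vertices to neighboring old ones. ∎

Let $\mathcal R$ be the ring of sequences in $R$ which converge in $\hat R$, and let $\mathfrak n$ be the ideal of null sequences. Since $\mathfrak n^2=\mathfrak n$, (6.1) gives $E_r(\mathcal R,\mathfrak n)=E_r(\mathfrak n)$. A word with coefficients in $\mathfrak n$ will be called a *null word*.

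**Lemma 6.4.** *For $\epsilon>0$ there are $\delta$ and $N$ such that every $h\in E_r(t^NR)$ with $\|h-I\|<\delta$ is the product of a word over $R$ of radius less than $\epsilon$.*

*Proof.* Let $\mathcal T=SL_r(\mathcal R,\mathfrak n)$. Let $\mathcal T_1\subset\mathcal T$ consist of the sequences whose terms are eventually products of words, with the upper limit of the radii at most $\epsilon/2$. This is a subgroup containing $E_r(\mathfrak n)$. By (6.1) it is normalized by $E_r(\mathcal R)$.

By Gaussian elimination, any $g\in SL_r(\hat R)$ near $I$ is a product of a bounded number of small elementary matrices. For the diagonal part we use that ${\rm diag}(1+ab,(1+ab)^{-1})$ is a product of four of them when $a$ and $b$ are small. Lift the factors to $\mathcal R$, and let $\chi(g)$ be the class of the product in $E_r(\mathcal R)\mathcal T_1/\mathcal T_1$. Then $\chi(g)\chi(g')=\chi(gg')$ near $I$. Further, $\chi(e_{ij}(\pm t^n))$ is the class of the constant sequence when $n$ is large.

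Write $h$ as a product of these monomial matrices, and close up the path by one step from $h$ to $I$. Fill this loop in $SL_r(\hat R)\cap G_N$ by Lemma 6.3. We find that $\chi(h)$ is the class of the constant sequence $h$. A late term of the sequence gives the required word. ∎

*Proof of Theorem 6.1.* Put $r'=r+2$. Call two words in $r'+1$ indices equivalent if they are related through words of radius less than $\epsilon$.

Let $\epsilon'$ be small. A closed word in $r'$ indices of radius less than $\epsilon'$ commutes, up to equivalence, with small generators $x_{i,r'+1}(p)$ and $x_{r'+1,j}(p)$. To see this, move the column or the row through the word. Every small $x_{ij}(p)$ is a commutator of two such generators. So the classes of these closed words form an abelian group $\Lambda$, which commutes with all words in $r'$ indices of radius less than $\epsilon'$.

Let $H=E_{r'}(R,t^{2N}R)$, with $N$ large. By Lemma 6.4 and (6.1), each $h\in H$ in a fixed neighborhood of $I$ is the product of a word $\ell(h)$ of radius less than $\epsilon'/4$. We choose $\ell(h^{-1})=\ell(h)^{-1}$ and $\ell(e_{ij}(p))=x_{ij}(p)$. To a small triangle in $H$ we assign the class in $\Lambda$ of the product of the words on its three sides. Since $\Lambda$ is central, this is a cocycle.

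Take a closed word of very small radius, and expand its generators into monomials. By Lemma 6.2 it is trivial in ${\rm St}_{r'}(t^{2N}R)$. That group is presented by the monomial generators and the Steinberg relations among them. So the path of the word bounds a diagram in $H$ whose cells are small, although they may lie far from $I$. The cocycle vanishes on each of these cells.

The path also bounds the cone from $I$, and on this cone the cocycle gives the class of the word. The difference of the two fillings bounds a small 3-chain, by Lemma 6.3. So the class of the word is trivial. ∎

## 7. Automorphisms as Loops of Matrices

Let $N_1=N(L_0)$. Let $\mathcal S$ be the group generated by the $N_1$-sparse swaps which avoid $L_0$, and by the automorphisms which respect $L_0$ and fix all points without $L_0$. By §4, $\mathcal S\subset\mathcal G$. The group $\mathcal S$ is normalized by every automorphism which respects $L_0$. So it makes sense in any presentation of $\Sigma$ in which $L_0$ corresponds to a vertex $w_0$.

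A conjugacy between graph shifts *respects* a vertex if it preserves the times of the visits to it and commutes with splicing there. Order the vertices, with $w_0$ first and $w$ last. Call a conjugacy *triangular* if, for each $v$, it matches the paths which use only vertices $\ge v$ and respects $v$ on them. We also require it to be the identity on paths which use only $w$. Call a graph *thin* if each vertex other than $w,w_0$ has at most one first return path of length at most $N_1$.

**Lemma 7.1.** (i) *Let $P,P'$ be the matrices of two graphs. Suppose $I-P'$ is obtained from $I-P$ by adding to row $v$ a polynomial combination of later rows. Then there is a triangular conjugacy between them which is the identity on paths avoiding $v$.*

(ii) *A triangular automorphism of a thin presentation of $\Sigma$ lies in $\mathcal S$.*

*Proof.* (i) Replace the edges leaving $v$ by the paths which continue them through later vertices, until they leave those vertices or their length exceeds $n$. This expansion is a conjugacy. It is linear in the row of $v$, and for large $n$ it kills the given combination of later rows. So the two expanded graphs have the same matrix, and we identify them by any bijection of parallel edges.

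(ii) Suppose that the automorphism is the identity on the paths using vertices $>v$. On the paths using vertices $\ge v$ we argue as in Lemma 4.1. There it is a product of swaps of parallel paths: initial segments, terminal segments and short excursions at $v$. These swaps make sense in the whole graph and are triangular.

Suppose $v\neq w_0$. If two sites of such a swap were at distance $n$, there would be two distinct closed paths of length $n$ at $v$. By thinness, the swaps are therefore $N_1$-sparse, and they avoid $L_0$. We remove them and proceed to the preceding vertex. What remains at $w_0$ lies in $\mathcal S$ by definition. ∎

**Matrices with negative entries.** The series of first returns to $w$ which avoid $w_0$ is $F=t^{2K}H_o$. It has a pole at $1/\lambda$. Let $c$ be a truncation of $F$ at a large degree, greater than $N_1$. Then $1-c$ has a simple root $\tau\in(0,1/\lambda)$. We fix $\rho\in(\tau,1/\lambda)$ so that it has no other root in $|t|\le\rho$.

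Inequalities between series are meant coefficientwise. For $p\in\hat R$ we write $p\succ0$ if $p/(1-c)\ge0$ and $p(\tau)>0$. The coefficient of $t^n$ in $p/(1-c)$ is
$$\text{const}\cdot p(\tau)\,\tau^{-n}+O(\|p\|\rho^{-n}).\tag{7.1}$$
A small perturbation does not change the coefficients of low degree. So $p\succ0$ is an open condition.

We fix a polynomial $g\ge0$ such that $g/(1-c)$ is a late tail of $1/(1-c)$. Its nonzero coefficients then increase geometrically.

We will use a finite set $V$ of vertices with *weights* $h_v\ge0$ in the $R$-module generated by $1$ and the entries of $H$. Each weight is a nonzero polynomial, or has coefficients asymptotic to a positive multiple of $\lambda^n$. We choose monomials $y_v$ of degree greater than $N_1$ with
$$c+\sum y_vh_v=F.$$
Twelve *standard* vertices, one of weight $2g$ and eleven of weight $g$, are fixed now, together with their $y_v$. For the other vertices, which will be introduced as needed, the degree of $y_v$ is very large. One further vertex takes up the remainder of $F$.

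A matrix $M=I-B$ over $\hat R$, indexed by $V$, has *exits* $x=Mh$. We call it *admissible* if
$$x_v\succ0\ \text{ for all }v,\qquad B+\frac{xy}{1-c}\ge0,\qquad B(0)\text{ is nilpotent}.$$
This is an open condition, by (7.1). In a column where $B\ge0$, the value of $y_v$ plays no role.

Suppose that $M$ and $x$ are polynomial. We complete $B$ to a matrix on $V\cup\{w,w_0\}$. The vertex $v$ has the entry $x_v$ in column $w$. The row of $w$ has entries $y$, $c$ and $t^{2K+1}$. The row of $w_0$ is a fixed nonnegative row of weight $H_o$, whose edges into $V$ are longer than $N_1$.

If $M$ is admissible, add to row $v$ the row of $w$ multiplied by a long truncation of $x_v/(1-c)$. The result is the matrix of a graph. Whether that graph is thin depends only on $B$ modulo $t^{N_1+1}$.

Let $\hat{\mathcal V}$ be the following simplicial complex. A simplex is a finite set of admissible matrices which differ by left multiplication by unitriangular matrices, for one order on $V$. We require that every matrix made by mixing their rows be thin. These mixtures are admissible; nilpotence of $B(0)$ persists because the trailing principal minors are unchanged. Let $\mathcal V$ be the corresponding complex over $R$.

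We traverse an edge of $\mathcal V$ by changing one row at a time. By Lemma 7.1, a path in $\mathcal V$ from a presentation of $\Sigma$ defines a conjugacy modulo $\mathcal S$. It depends only on the homotopy class of the path.

**The loop.** Let $N\ge N_1$ be large, and let $\alpha$ be as in Lemma 5.3. We call the orbits of period at most $N$ *short*.

By the decomposition theorem of Williams [LM, §§7.1–7.2], $\alpha$ is given by a closed chain of primitive graphs $A_k$, on disjoint vertex sets $V_k$, with $k$ taken modulo some $n\ge3$. Consecutive graphs are induced by a bipartite graph with matrices $E_k$ from $V_{k-1}$ to $V_k$, and $F_k$ back:
$$E_kF_k=tA_{k-1},\qquad F_kE_k=tA_k.$$
One of $E_k,F_k$ has edges of length 0, and the other has edges of length 1. By inserting a step and its inverse, we may assume that both possibilities occur.

We pass to high block presentations, so that $A_0$ is a higher block graph of $A$. Then the short orbits are disjoint simple cycles in each bipartite graph, with no other edges between their vertices. Also, a vertex which has a predecessor and a successor on short cycles lies on one itself.

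Put $H_k=E_{k+1}\cdots E_nH$. Since $\alpha$ is inert, $H_0-H_n$ is polynomial. Let $v_k$ be the coefficient of $H_k$ in a fixed large degree. Choose integers $\theta_k\ge0$ which increase along the edges of length 0. For $m$ much larger, give $V_k$ the weights
$$h_k=(\text{terms of }H_k\text{ of degree}\ge m)-\theta_kt^mv_k.$$
Then $h_{k-1}-E_kh_k$ and $h_k-F_kh_{k-1}$ are vectors of nonzero, nonnegative polynomials.

**Proposition 7.2.** *There is a loop $\gamma$ in $\mathcal V$, running through these bipartite graphs, whose automorphism $\varphi'$ satisfies $\varphi^{-1}\varphi'\in\mathcal G$.*

*Proof.* Fix $k$. Every weight has the form $mh_k+x$ with polynomial $m\ge0$ and $x\ge0$, $x\neq0$. To see this, take any polynomial expression for it, expand it by a high power of $tA_k$, and apply the Perron–Frobenius theorem. For a polynomial weight we take $m=0$.

Let $P_k$ consist of the $k$th bipartite graph, together with such a row for each other vertex. By Lemma 5.2, every polynomial relation between $h_k$ and $1$ is a combination of the rows of $I-tA_k$ with their exits. So the row of a vertex with no incoming edge from $V$ may be replaced by any other such row, by a unitriangular operation.

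Starting from $P_k$, expand the rows of $V_k$ through $V_{k-1}$. Replace the rows outside $V_k$, giving $V_{k+1}$ the rows $F_{k+1}$. Undo the expansion of $V_k$ through $V_{k+1}$, and replace the other rows again. This leads to $P_{k+1}$, and it defines $\gamma$.

We base $\gamma$ at the stage where the only cycles in $V$ are those of $A_0$. That graph is obtained from the presentation in §5 by passing to higher blocks, changing the column of $w$, adding vertices with no incoming edges, and changing the rows of $w$ and $w_0$. By the construction in Lemma 7.1(i) and its transpose, these steps respect both walls and induce the identity on $\Omega$.

Along $\gamma$ all matrices are nonnegative, and the row of $w$ is not used. If we choose the bijections of edges given by the chain, then $\varphi'$ respects $L$ and $L_0$ and equals $\alpha$ on $\Omega$. Now apply Lemma 4.1. ∎

## 8. Contracting the Loop

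It remains to show that $\gamma$ gives an element of $\mathcal S$. We first choose the constants.

By (7.1) there is $\delta_0<\rho^{N_1}$ with the following property. On vertices of weight $g$ or $2g$, a matrix $I-B$ with $\|B\|<\delta_0$ is admissible provided that $B\ge0$ outside the standard columns.

We take $\delta$ much smaller than $\delta_0$, and much smaller than the numbers given by Theorem 6.1 for $r=5,6$ and $\epsilon=\delta_0/10$. *Small* will mean of norm at most an absolute constant times $\delta$. We may assume that $(t-p)g\succ0$ for small $p$. Fix $l$ with $\rho^l<\delta$. Finally we choose the number $N$ of §7 so that
$$\eta=\exp\Big(\sum_{k>N}\frac{{\rm tr}A^k}k\rho^k\Big)-1<\delta^2\rho^{l}.$$
This is possible because $\rho\lambda<1$.

The simplices used below, like the edges of $\gamma$, satisfy the thinness condition. To check this, ignore the terms of degree greater than $N_1$ and the vertices which lie on no cycle. Then either the only cycles are single loops at distinct vertices, or all the matrices have the form $UM$ with $M$ thin and $U\ge0$ unitriangular. In the second case each mixture has inverse at most $M^{-1}$.

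**Negligible loops.** A path in $\hat{\mathcal V}$ can be lifted to $\mathcal R$, starting from any sequence of presentations which converges to its initial vertex. By openness, the late terms of the lift are paths in $\mathcal V$. We call a loop *negligible* if its lifts can be closed up by null words so that their late terms give elements of $\mathcal S$.

A null word can be moved across an edge. Indeed, let the edge be $x_{i*}(u)$, which changes row $i$. If $k\ne i$, it lies in a common unitriangular group with $x_{jk}(p)$. For $k=i$, we keep one vertex $m$ in reserve, so that $u_m=0$, and we write $x_{ji}(p)=[x_{jm}(p'),x_{mi}(p'')]$. Each of these factors lies in a common unitriangular group with $x_{i*}(u)$.

It follows that the choice of lift is immaterial, and that products and conjugates of negligible loops are negligible. Loops which are null-homotopic in $\hat{\mathcal V}$ are negligible.

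**Diagonalization.** Call $M=I-B$ *positive* if $B\ge0$, the exits are $\succ0$, and $B(\rho)$ has spectral radius less than 1. Given an order, we may first eliminate all edges to later vertices, and then all edges to earlier ones. Each step is a multiplication by a nonnegative unitriangular matrix over $\hat R$. This gives a path from $M$ to a positive diagonal matrix.

Suppose that two orders differ by exchanging adjacent vertices $i,j$. Both paths are homotopic to paths through the block diagonal form in which $i$ and $j$ are kept together, in a block
$$\begin{pmatrix}1-f&-a\\-b&1-f'\end{pmatrix}.\tag{8.1}$$
This holds because the block unitriangular matrices, together with $x_{ij}$ or with $x_{ji}$, lie in a unitriangular group. We call the path through (8.1) between its two diagonal forms a *symbol*. It is null-homotopic if $ab=0$. We call it *small* if $a,b,f,f'$ are small.

**Lemma 8.1.** *The loop $\gamma$ is freely homotopic in $\hat{\mathcal V}$ to a loop of small symbols on vertices of weight $2g$.*

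*Proof.* Over $\hat R$, we may replace the rows of vertices with no incoming edges by rows of the identity. This is a homotopy, as we see by putting those vertices first.

Choose a point on each short orbit. It marks a vertex in each $V_k$, and consecutive marked vertices are joined by an edge of length 0. The marking closes up around the chain because $\alpha$ fixes the point.

Write $V_k=W_k\cup J_k$, where $J_k$ consists of the vertices on short cycles. Order $V_k$ with $W_k$ first and the marked vertices next. Then the $k$th step of $\gamma$ is homotopic to the sequence of symbols, for the $k$th bipartite graph, which leads through the orders
$$W_{k-1}J_{k-1}W_kJ_k,\quad W_{k-1}W_kJ_{k-1}J_k,\quad W_kW_{k-1}J_{k-1}J_k,\quad W_kW_{k-1}J_kJ_{k-1},\quad W_kJ_kW_{k-1}J_{k-1}.$$
The first and last changes of order give trivial symbols, by the high block condition. The third gives one nontrivial symbol for each short orbit, on its two marked vertices. Paths on disjoint sets of vertices commute. So $\gamma$ splits into a loop on $\bigcup W_k$ and one loop for each short orbit.

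*Short orbits.* Let the period be $\kappa$. Each symbol has $f=f'=0$ and $\{a,b\}=\{1,t^\kappa\}$. It moves the entry $1-t^\kappa$ between two vertices whose weights satisfy $h\succ h'\succ t^\kappa h$.

If $h\succ h'\succ h''\succ t^\kappa h$, then the triangle of these moves is null-homotopic. Indeed, its sides compare the three diagonal forms of a single cycle with edges $1,1,t^\kappa$.

Take a large integer $Q$. Add $Qt^mg$ to all the weights in the loop, with $m$ very large, and then decrease $m$ to $0$ one step at a time. Each stage uses a new set of vertices. Consecutive loops are joined by squares, and the diagonal from the largest weight to the smallest divides each square into two triangles as above. Here we use $(1-t)g\succ0$, and openness at the first stage. The last loop is coned off by a vertex of weight $Qg$, since $Qg\succ t^\kappa(h+Qg)$ for large $Q$. So these loops are null-homotopic.

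*Balancing.* In the remaining loop, the determinant on $\bigcup W_k$ is $\prod(1-t^{|p|})$, taken over the orbits $p$ which are not short. Its reciprocal is within $\eta$ of 1, and it dominates $1+f+f'+ab$. So $\|f\|$, $\|f'\|$ and $\|a\|\|b\|$ are at most $\eta$. For the same reason, every product of diagonal entries is within $2\eta$ of 1.

Suppose that $\|b\|>\delta$. Add a vertex $j'$ of weight $t^lh_j+t^m$, with $m$ large, and a single edge $t^l$ from $j'$ to $j$. Redirect the edges which enter $j$ to $j'$, shortening them by $l$. This gives a positive matrix on $i,j,j'$.

Its six orders give a null-homotopic hexagon of symbols. One side is the given symbol, two are trivial, and two are small. The last has off-diagonal entries $t^{-l}a$ and $t^lb$. We repeat this until $\|b\|\le\delta$. At that point $\|a\|\le\eta/(\delta\rho^l)<\delta$. So we may assume that all symbols are small.

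*Changing weights.* Suppose that a loop $M=I-B$ is admissible for two systems of weights $h,h'$, and that $h\succ h'\succ Bh$ along it. Take two copies of the vertices, with these weights, and consider the path
$$\begin{pmatrix}M&0\\0&I\end{pmatrix},\quad\begin{pmatrix}M&0\\-B&I\end{pmatrix},\quad\begin{pmatrix}I&-I\\-B&I\end{pmatrix},\quad\begin{pmatrix}I&-I\\0&M\end{pmatrix},\quad\begin{pmatrix}I&0\\0&M\end{pmatrix}.\tag{8.2}$$
When row $i$ of $M$ is changed, each of the four resulting squares is a simplex. With $j$ standing for the other vertices, and primes for the second copy, suitable orders are $i'j'ij$, $ii'jj'$, $i'j'ij$ and $iji'j'$. So the loops on the two copies are freely homotopic.

We apply this to pass from $h$ to $h+Qt^mg$, with $m$ decreasing from a large value to $0$, and then to $Qg,(Q-1)g,\dots,2g$. The inequalities hold because the rows of $B$ are small and $Q$ is large. ∎

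Let $S$ be a set of five standard vertices of weight $g$. They have not been used so far.

**Lemma 8.2.** *Modulo negligible loops, $\gamma$ is a closed word over $\hat R$ of small radius in the indices $S$.*

*Proof.* Words in $S$ commute with all paths which do not involve $S$. A product of closed words of small radius has small radius. So it suffices to write the loop of Lemma 8.1 as a product of conjugates of loops for which the conclusion holds.

Let $0$ be the standard vertex of weight $2g$. We *collect* a diagonal entry $u_i=1-f$ into the entry $u_0$ as follows. Take the symbol on $(i,0)$ with $a=t^l$, $b=t^{-l}f$ and no loops, and multiply its column $0$ by $u_0$. This is a small path from ${\rm diag}(u_i,u_0)$ to ${\rm diag}(1,u_iu_0)$. It is admissible, since negative coefficients occur only in a standard column.

Collecting all the entries in some order joins each diagonal matrix of our loop to one and the same matrix. Throughout, $u_0$ stays within $2\eta$ of 1. Exchanging two adjacent vertices $i,j$ in the order changes this path by a small loop on $i,j,0$. A symbol on $i,j$ also gives such a loop, if we collect $i$ and $j$ first. So $\gamma$ is a product of conjugates of small loops on three vertices.

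By (8.2) we transfer each of these to a small loop $\ell$ on three standard vertices of weight $g$ outside $S$. Let $\ell'$ be the same word on three vertices of $S$. A lift of $\ell\ell'^{-1}$ has product $P\oplus P^{-1}$ with $P\in SL_3(\mathcal R,\mathfrak n)$. By the relative Whitehead lemma this lies in $E_6(\mathcal R,\mathfrak n)=E_6(\mathfrak n)$.

So a null word closes up the lift to a small closed word on six standard vertices. By Theorem 6.1 its late terms are null-homotopic in $\mathcal V$, using three more standard vertices. Thus $\ell\ell'^{-1}$ is negligible. ∎

*Proof of Theorems 1 and 2.* By Lemma 8.2, for large $m$ the loop $\gamma$ gives the same automorphism modulo $\mathcal S$ as a closed polynomial word $\ell_m\nu_m$. Here $\ell_m$ is a word in $S$ of small radius, and $(\nu_m)$ is a null word. We may assume that three further vertices have been left unused.

Let $P_m\in SL_5(R)$ be the product of $\ell_m$. Then $P_m\to I$, and for each $n$ it eventually lies in $E_{|V|}(t^{2n}R)$. The ring $\mathbf Z[t]$ has stable rank at most 3. So injective stability for relative $K_1$ [V1] gives
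$$P_m\in E_5(R,t^{2n}R)\subset E_5(t^nR).$$
By Lemma 6.4, $P_m$ is the product of a word $\nu_m'$ in $S$ whose radius tends to 0.

Now $\ell_m(\nu_m')^{-1}$ is a closed word of small radius on five standard vertices. It is null-homotopic in $\mathcal V$, by Theorem 6.1 and the choice of $\delta$. The word $\nu_m'\nu_m$ is closed, it uses a fixed set of indices, and its radius tends to 0. Since admissibility is open, Theorem 6.1 shows that it too is null-homotopic for large $m$.

Hence $\varphi'\in\mathcal S$, and $\varphi\in\mathcal G$ by Proposition 7.2. So $\mathcal G$ contains every inert automorphism. By §1, $\mathcal G\subset\Gamma$ and every element of $\Gamma$ is inert. The three groups are therefore equal. ∎
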